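\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Solitary waves of prescribed speed on deep water]
{Solitary gravity--capillary waves of prescribed speed on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional irrotational gravity--capillary waves on water of infinite depth. Solitary waves of small amplitude are known to exist at speeds slightly below the least speed $c_*$ of linear waves. We prove that a solitary wave, with immersed free surface, exists at every speed $0<c\le\frac9{10}c_*$. The monotonicity trick and a bubbling analysis give long periodic waves of Morse index at most one at almost every speed. We then compare the second variation with a Schr\"odinger operator on the free surface and deduce an a priori bound for the length, which removes the exceptional speeds.
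\end{abstract}

\maketitle

\section{Introduction}

A basic question about steady water waves is at which speeds a solitary wave can travel. We study it for a two-dimensional irrotational flow of unit density and infinite depth, with gravity $g>0$ and surface tension $T>0$. Let $\HH$ be the lower half-plane, with variable $\zeta$ and $\xi=\re\zeta$. A \emph{wave of speed $c$} is a holomorphic map $z=x+iy$ on $\HH$, smooth up to the boundary, such that $z'\ne0$ on $\overline\HH$, $z'\to1$ as $\im\zeta\to-\infty$, and
\begin{equation}\label{eq:phys}
\frac{c^2}{2|z'|^2}+gy-T\kappa=\frac{c^2}2\qquad\text{on }\R .
\end{equation}
Here $c\zeta$ is the complex potential in the frame of the wave and $\kappa$ is the curvature of the free surface $z(\R)$. The wave is \emph{solitary} if the boundary values of $y$ and $z'-1$ belong to $L^2(\R)$ and tend to zero at infinity, and $y\not\equiv0$.

Linear waves satisfy $c^2=g/k+Tk$, so their least speed is $c_*=(4gT)^{1/4}$. Longuet-Higgins \cite{LH} and Vanden-Broeck and Dias \cite{VD} computed solitary waves of speed $c<c_*$. As $c$ decreases, the computed waves of depression grow and overturn, and near $c=0.66\,c_*$ their surface touches itself. Existence was proved by Iooss and Kirrmann \cite{IK} for $c$ close to $c_*$. Buffoni \cite{Bu} and Groves and Wahl\'en \cite{GW} obtained solitary waves by minimizing the energy at small momentum. In their approach the speed is a Lagrange multiplier, again close to $c_*$. Both $g$ and $T$ are needed \cite{IT}, and we refer to \cite{Survey} for a survey.

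All these existence results concern small amplitudes, and they leave open whether one can prescribe a speed away from $c_*$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g,T>0$. For every $c$ with $0<c\le\frac9{10}c_*$ there exists a solitary wave of speed $c$.
\end{theorem}

The theorem has two limitations. First, our a priori bound does not reach the interval $(\frac9{10}c_*,c_*)$; see Remark \ref{rem:rest}. Second, the free surface is an immersed curve, and we do not decide for which speeds it is embedded. In view of \cite{LH}, self-intersections are to be expected at low speeds.

From now on we choose units in which $g=T=1$ and put $\gamma=c^2/2=(c/c_*)^2$. On $\R$ we write $z'=ve^{i\theta}$ and $ds=v\,d\xi$, so that $\kappa=\theta'/v$. Then \eqref{eq:phys} reads
\begin{equation}\label{eq:bern}
\theta'=\frac\gamma v-bv,\qquad b=\gamma-y .
\end{equation}
We obtain solitary waves as limits of periodic ones. A real $\ell$-periodic function $y$ determines $z=\zeta+w$, where $w$ is bounded and holomorphic, $\im w=y$ on $\R$, and $\re w$ has mean zero. Then $x'=1+\Lambda y$, with $\Lambda=(-\partial_\xi^2)^{1/2}$. Periodic waves are critical points of Babenko's functional \cite{Ba} with a length term,
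\begin{equation}\label{eq:J}
J(y)=S(y)+\frac12\int y^2x'-\gamma\int y\Lambda y,\qquad S(y)=\int(v-x')=\int(v-1).
\end{equation}
Unless indicated otherwise, integrals are taken with respect to $\xi$ over one period. The \emph{index} of a periodic wave is the Morse index of $J$.

\begin{theorem}\label{thm:per}
Let $0<\gamma<1$ and $\ell\ge4$. There is a measurable function $R_\ell\colon(1,2)\to[0,\infty]$ with $\int_1^2R_\ell\,d\sigma\le14$ and the following property. If $R_\ell(\sigma)<\infty$, there is a wave with parameter $\gamma/\sqrt\sigma$ and period $\ell/\sqrt\sigma$ which has index at most one and satisfies $0<J\le10$ and $S\le R_\ell(\sigma)$.
\end{theorem}

The bound $R_\ell$ may degenerate as we approach a given speed, because the wave could become a longer and longer train of bounded action. The next result excludes this.

\begin{theorem}\label{thm:bound}
There is an absolute constant $C$ such that $S\le C$ for every periodic wave with $0<\gamma\le0.81$, period $\ell\ge10^4$, index at most one and $J\le10$.
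\end{theorem}

For Theorem \ref{thm:per} we use Struwe's monotonicity trick \cite{St}, with the explicit entropy bound of \cite{BGS,Ga}. The main obstacle is that a drop of water may split off through a thin neck. The index allows such a concentration at one point only, and a Pohozaev identity in the neck rules it out. For Theorem \ref{thm:bound} we complexify the second variation, a device known from minimal surfaces \cite{MM}, and bound it from above by a local Hermitian form. The plan of combining the monotonicity trick with an index bound in order to reach a prescribed speed is due to Bellazzini and Ruiz \cite{BR}, who used it for the Gross--Pitaevskii equation. For the Morse index of waves without surface tension, see \cite{Sh}.

\section{A regularized problem}\label{sec:reg}

Besides basic properties of conjugate functions \cite{Gar}, we use two classical facts.
\begin{itemize}
\item[(N)] If functions in the Hardy space $H^1$ of the disc converge locally uniformly and their norms converge to the norm of the limit, then they converge in norm \cite{Ne}.
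\item[(RH)] Let $f,h$ belong to the Hardy space $H^2$ of a half-disc. Suppose that $h=a_1\bar f+a_2f+a_3$ on the diameter, where $a_i\in C^{j,\alpha}$, $j\ge0$, $0<\alpha<1$, and $a_1\neq0$. Then $f$ and $h$ are of class $C^{j,\alpha}$ on smaller half-discs, with the corresponding estimates. This is the regularity theory of linear Riemann--Hilbert problems.
\end{itemize}

Fix $0<\gamma<1$ and $\ell\ge4$. Let $\Phi$ be a smooth function which vanishes on $[0,1]$, with $\Phi''$ nondecreasing, positive on $(1,\infty)$ and equal to $1$ on $[2,\infty)$. Put $\Phi_M(v)=M\Phi(v/M)$. For any function $\Psi$ we write $\Psi^*(v)=v\Psi'(v)-\Psi(v)$. For every $\eps>0$ we have, uniformly in $M$,
\begin{equation}\label{eq:Phi}
v\Phi_M'+v^2\Phi_M''\le\eps v+C_\eps\Phi_M^*,\qquad v\le2M+C\Phi_M^* .
\end{equation}
For $n>2/\gamma$, let $b=b_n(y)$ be smooth, positive, convex and nonincreasing, with $b=\gamma-y$ for $y\le\gamma-1/n$. Put $V(y)=\int_0^y(\gamma-b)$. For $\sigma\in[1,2]$ and $\delta\in\{1,\frac12,\frac13,\dots\}$ set
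\begin{gather*}
\Psi(v)=\sigma\sqrt{v^2+\delta^2}+\Phi_M(v),\qquad M=e^{n(3-\sigma)},\\
E_\sigma(y)=\int\big(\Psi(v)-\Psi(1)+V(y)x'-\gamma y\Lambda y\big).
\end{gather*}
Since $\int v\ge\ell$, Jensen's inequality gives
\begin{equation}\label{eq:dsigma}
\begin{split}
\partial_\sigma E_\sigma&=\int\big(\sqrt{v^2+\delta^2}-\sqrt{1+\delta^2}\big)+n\int\Phi_M^*(v)\\
&\ge(S-\delta\ell)_++n\int\Phi_M^*(v).
\end{split}
\end{equation}
Moreover $E_\sigma$ is convex in $\sigma$, because $t^2\Phi''(t)\ge\Phi^*(t)$. We first restrict $E_\sigma$ to trigonometric polynomials of degree at most $N$.

\begin{lemma}\label{lem:mp}
There is $m_0=m_0(\gamma,\ell)>0$ such that the following holds for $n$, $N$ and $1/\delta$ large. There is a polynomial $y_1$ with $E_\sigma(y_1)<0$ for all $\sigma\in[1,2]$, and the mountain pass level $m(\sigma)$ of $E_\sigma$ between $0$ and $y_1$ lies in $[m_0,10]$.
\end{lemma}

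\begin{proof}
Let $q=e^{-2\pi i\zeta/\ell}$ and $w=-it\big(1+\frac{q-r}{1-rq}\big)$, where $0\le t\le3$ and $0<r<1$. This function maps one period of $\HH$ onto the disc of radius $t$ about $-it$. Hence $y\le0$, $\int|w'|=2\pi t$, and
\[
\frac12\int y^2\Lambda y=\iint(\im w)|w'|^2=-\pi t^3 .
\]
Also $\int y^2\to0$ as $r\uparrow1$. We fix $r$ close to $1$, take $M$ so large that $\Phi_M(v)=0$ along the path, and approximate by polynomials. This gives a path with $E_\sigma\le4\pi t-\pi t^3+\frac1{10}<10$. Its endpoint is $y_1$.

Every path from $0$ to $y_1$ meets the set $\|w\|_\infty=\eps$, where $\eps$ is small. On this set put $X=\xi-x$ and integrate $v\ge\sqrt{1-X^2}\,x'+Xy'$. Since $x'=1-X'$, $\int Xy'=\int y\Lambda y$ and $\int X^2\le\int y^2$, we get $\int y\Lambda y\le S+\frac{1+\eps}2\int y^2$. Also $|\frac12\int y^2\Lambda y|\le\eps\int y\Lambda y$. Therefore
\[
E_\sigma\ge\tfrac{1-\gamma}4\Big(S+\int y^2\Big)-\delta\ell .
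\]
Finally, $S+\int y^2$ is bounded away from zero on this set. Otherwise (N) would give $z'\to1$ in $L^1$, and so $w\to0$ uniformly.
\end{proof}

The function $m$ is nondecreasing. We define, for almost every $\sigma$,
\[
R_\ell(\sigma)=4+\liminf_{n\to\infty}\,\liminf_{\delta\to0}\,\liminf_{N\to\infty}m'(\sigma),
\]
and we put $R_\ell=\infty$ where one of the derivatives does not exist. By Fatou's lemma $\int_1^2R_\ell\le14$. We fix $\sigma$ with $R_\ell(\sigma)<\infty$ and pass to subsequences which realize the three lower limits.

\begin{lemma}\label{lem:crit}
For $n$ large and $\delta$ small along these subsequences, $E_\sigma$ has a smooth critical point of index at most one such that
\begin{equation}\label{eq:entropy}
m_0\le E_\sigma\le10,\qquad S+n\int\Phi_M^*(v)\le R_\ell(\sigma),\qquad\|y\|_\infty\le C,
\end{equation}
where $C$ does not depend on $n$ and $\delta$.
\end{lemma}

\begin{proof}
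Let $\eps_j\downarrow0$, and choose paths on which $E_{\sigma+\eps_j}\le m(\sigma+\eps_j)+\eps_j$. At their points with $E_\sigma\ge m(\sigma)-\eps_j$, convexity in $\sigma$ gives $\partial_\sigma E_\sigma\le m'(\sigma)+3$ for large $j$. By \eqref{eq:dsigma} these points satisfy the second bound in \eqref{eq:entropy}. So the oscillation of $y$ is bounded, and $E_\sigma\ge\int V(y)-C(1+\bar y_-)$, where $\bar y_-$ is the negative part of the mean of $y$. As $V$ grows quadratically at $-\infty$ and linearly at $+\infty$, the third bound follows. Appendix \textbf{A} now gives a polynomial critical point of index at most one which satisfies \eqref{eq:entropy}.

Let $N\to\infty$. The Hessian of $\Psi(|\cdot|)$ on $\C$ is bounded and uniformly positive. Thus the critical points $y_N$ are bounded in $W^{1,2}$, and a subsequence has a weak limit $y$. Testing with $y_N$ minus the projection of $y$ shows that the convergence is strong. Hence $y$ is critical, has index at most one, and satisfies \eqref{eq:entropy}.

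For a periodic holomorphic variation $\varphi$ of $z$, the first variation is
\begin{equation}\label{eq:first}
\re\int\Big(\Psi'(v)\frac{\bar z'}v\,\varphi'+i(b\bar z'-\gamma)\varphi\Big)=0 .
\end{equation}
Equivalently,
\begin{equation}\label{eq:EL}
\Psi'(v)\frac{\bar z'}v=U+G,\qquad U'=i(b\bar z'-\gamma),
\end{equation}
where $U$ and $G$ are periodic and $G$ extends holomorphically to $\HH$. Difference quotients and uniform convexity give $z'\in W^{1,2}$. We differentiate \eqref{eq:EL} and apply (RH) repeatedly to $(z'',G')$. This shows that $z$ is smooth.
\end{proof}

Differentiating \eqref{eq:EL} and multiplying by $iz'$, we find
\[
v\Psi'(v)\theta'+bv^2+i\,\partial_\xi\Psi^*(v)=(\gamma+iG')z'=:H .
\]
The function $H$ is holomorphic and tends to $\gamma$ as $\im\zeta\to-\infty$, so it is determined by its imaginary part. This gives
\begin{gather}
H(\zeta)=\gamma-\frac1\pi\int_\R\frac{\Psi^*(v(t))}{(\zeta-t)^2}\,dt,\label{eq:H}\\
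v\Psi'(v)\theta'+bv^2=\gamma+\Lambda\Psi^*(v).\label{eq:rbern}
\end{gather}
For a variation $\varphi=\varphi_1+i\varphi_2$ with $\varphi'=\mu z'$, where $\mu$ is bounded and holomorphic, the second variation is
\begin{equation}\label{eq:Q}
Q(\varphi)=\int\big(v\Psi'(v)(\im\mu)^2+v^2\Psi''(v)(\re\mu)^2-b_yx'\varphi_2^2-2b\varphi_2\varphi_1'\big).
\end{equation}
A periodic wave satisfies \eqref{eq:first}--\eqref{eq:Q} with $\Psi(v)=v$, $b=\gamma-y$ and $G'=i\gamma(1-1/z')$. We regard it as the case $\sigma=1$, $\delta=0$, $M=\infty$. Here too $b>0$. Indeed, at a maximum of $y$ we have $x'\ge1$ and $\theta'\le0$, so that \eqref{eq:bern} gives
\begin{equation}\label{eq:top}
\min b\ge\gamma/\max v^2 .
\end{equation}

\begin{lemma}\label{lem:eps}
Let $z$ be as in Lemma \ref{lem:crit}, or a periodic wave with $\gamma<1$. Assume that
\begin{equation}\label{eq:B}
|y|\le B,\qquad\int_I\big(v+\Phi_M^*(v)\big)\le B\quad\text{for all intervals $I$ of length }1 .
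\end{equation}
There is $\eta=\eta(B)>0$ such that, for $\xi_1\in\R$ and $0<r\le1$,
\begin{equation}\label{eq:eps}
\int_{|\xi-\xi_1|<r}v<\eta\quad\Longrightarrow\quad v\le6/r\ \text{ for }|\xi-\xi_1|<r/2 .
\end{equation}
\end{lemma}

\begin{proof}
We use a nonlinear maximum principle in the manner of \cite{CV}. The function $|z'|$ is subharmonic, and its outer normal derivative is $-v\theta'$ where $v>0$. Hence $-v\theta'\ge\Lambda v$, and \eqref{eq:rbern} gives
\begin{equation}\label{eq:sub}
\Psi'(v)\Lambda v+\Lambda\Psi^*(v)\le bv^2 .
\end{equation}
Let $\tau$ be the least number with $v\le\omega:=\tau r/(r^2-(\xi-\xi_1)^2)$ for $|\xi-\xi_1|<r$. It suffices to show $\tau\le4$, so suppose $\tau>4$. Let $\xi_0$ be a point of contact, $v_0=v(\xi_0)$ and $2d=r-|\xi_0-\xi_1|$. Then $v_0d>1$. For $|\xi-\xi_0|<d$ we have
\[
v_0/3\le\omega\le4v_0,\qquad|\omega''|\le Cv_0/d^2,\qquad|(\Psi^*\circ\omega)''|\le C\Psi'(v_0)v_0/d^2 .
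\]
Recall that $\Lambda h(\xi_0)=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{h(\xi_0)-h(t)}{(t-\xi_0)^2}dt$. For $h=v$ and $h=\Psi^*(v)$, the region $|t-\xi_0|>d$ contributes at least $-C(B)/d^2$. In the remaining region we compare $v$ with $\omega$, using that $\Psi^*$ is nondecreasing. We obtain $\Lambda\Psi^*(v)\ge-C(B)\Psi'(v_0)v_0^2$ at $\xi_0$. With $\rho=3\eta/v_0<d$ we also obtain
\[
\Lambda v(\xi_0)\ge\frac1{\pi\rho^2}\int_{|t-\xi_0|<\rho}(\omega-v)-C(B)v_0^2\ge\Big(\frac1{9\pi\eta}-C(B)\Big)v_0^2 .
\]
For small $\eta$ this contradicts \eqref{eq:sub}, since $\Psi'(v_0)\ge\frac12$.
\end{proof}

We now let $\delta\to0$ with $n$ fixed, and indicate the dependence on $\delta$. By \eqref{eq:entropy} the functions $v_\delta$ are bounded in $L^2$, and then in $L^\infty$ by Lemma \ref{lem:eps}. Along a subsequence, $z_\delta\to z$ and $U_\delta\to U$ uniformly. Convexity and \eqref{eq:EL} give
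\[
\int\Psi_\delta(v)-\int\Psi_\delta(v_\delta)\ge\re\int U_\delta\,(z'-z_\delta')\to0 .
\]
Both $\int v$ and $\int\Phi_M(v)$ are weakly lower semicontinuous, so $\int v_\delta\to\int v$. By (N), $z_\delta'\to z'$ in $L^1$. Since $z'\neq0$ almost everywhere, \eqref{eq:entropy}--\eqref{eq:H} and Lemma \ref{lem:eps} pass to the limit, with $\Psi(v)=\sigma v+\Phi_M(v)$ and with $z'$ and $G$ bounded. Using the variations $\varphi_\delta'=\mu z_\delta'$, we see that the form \eqref{eq:Q} still has index at most one.

By an \emph{approximate wave} we mean either one of these limits, or a periodic wave with $\gamma<1$, period at least $4$ and index at most one.

\section{Bubbling analysis}

\begin{proposition}\label{prop:comp}
Let $z_n$ be approximate waves with the same $\sigma$, with parameters $\gamma_n\to\gamma>0$ and with arbitrary periods. Suppose that \eqref{eq:B} holds with a fixed $B$, and that the integral of $\Phi_{M_n}^*(v_n)$ over a period tends to zero. Then $\sup_n\|v_n\|_\infty<\infty$.
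\end{proposition}

\begin{proof}
We pass to subsequences freely and often omit the index $n$. Suppose that $\lambda=1/\|v\|_\infty\to0$. We place the origin at a Lebesgue point with $v(0)\ge1/(2\lambda)$. By \eqref{eq:eps},
\begin{equation}\label{eq:mass}
\int_{|\xi|<13\lambda}v\ge\eta .
\end{equation}

\emph{Step 1: $|\xi|v\le C$ on $[-1,1]$.}
Otherwise there are Lebesgue points $\xi_n\in[-1,1]$ with $|\xi_n|v(\xi_n)\to\infty$. By \eqref{eq:eps}, the integral of $v$ over the interval of radius $13/v(\xi_n)$ about $p$ is at least $\eta$, both for $p=0$ and for $p=\xi_n$. By \eqref{eq:B} and Green's formula, $|z'|^2=|\nabla\im z|^2$ has bounded integral over unit half-discs. The pigeonhole principle and the Courant--Lebesgue lemma give $K\to\infty$ and $\rho\ge13/v(\xi_n)$ with $K^2\rho\le|\xi_n|/2$ such that, for both $p$,
\[
\int_{\rho<|\xi-p|<K^2\rho}v\to0,\qquad\int_{\HH\cap\{|\zeta-p|=\rho\}}|z'|\,|d\zeta|\to0 .
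\]

Fix $p$. Let $D$ be the half-disc of radius $\rho$ about $p$, and $I$ its diameter. Put $l=\int_Iv\ge\eta$ and $Z=Z_1+iZ_2=z-z(p-\rho)$. For $a\in\{1,i\}$, let $\varphi_a$ be the sum of all translates by periods of
\[
\int_{-\infty}^\zeta a\Big(1+\frac{i(t-p)}{K\rho}\Big)^{-4}z'(t)\,dt .
\]
By Cauchy's theorem this integral also vanishes at $+\infty$. We have $\varphi_a'=\mu z'$ with $\mu$ uniformly bounded. On $I$, $\mu=a+o(1)$ and $\varphi_a=aZ+o(1)$. Over the rest of the period, the integral of $|\mu|v+|\varphi_a|(1+v)$ tends to zero. The terms with $\Phi_M$ in \eqref{eq:first} and \eqref{eq:Q} tend to zero by \eqref{eq:Phi}. So Green's formula on $D$, with $dA=|z'|^2\,d\xi\,d\im\zeta$ and $b=b(\im z)$, gives up to errors $o(1)$
\begin{align*}
\sigma l&=\int_D(2b+b_yZ_2)\,dA,\\
Q(\varphi_1)&=-\int_D(2b+4b_yZ_2+b_{yy}Z_2^2)\,dA,\\
Q(\varphi_i)&=\sigma l-\int_D(2b+b_{yy}Z_1^2)\,dA .
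\end{align*}
The first line is \eqref{eq:first} for $a=1$. As $b$ is convex, $Q(\varphi_1)+3Q(\varphi_i)\le-\sigma l+o(1)$. Thus for each of the two centres one variation has $Q\le-\eta/5$. The mixed term between the two centres tends to zero, so the index is at least two. This is a contradiction.

\emph{Step 2: the equation away from the bubble.}
By \eqref{eq:mass} and \eqref{eq:Phi}, $M\lambda\ge1/C$. Hence $\Phi_M'(v)\le C$, and by Step 1 the part of $\{v>M\}$ in $[-1,1]$ lies in $\{|\xi|\le C\lambda\}$. Put $q=\frac1\pi\int_{-1}^1\Phi^*_M(v)\to0$. For a large constant $C_1$, \eqref{eq:H} gives
\[
H=h_1^2-q\zeta^{-2}h_2^2\qquad\text{for }C_1\lambda\le|\zeta|\le\tfrac12 .
\]
Here $h_1$ and $h_2$ are holomorphic and real on the real axis, and $h_1-\sqrt\gamma$, $h_2-1$, $\zeta h_1'$, $\zeta h_2'$ are as small as we please. At a zero of $H$ the number $\zeta h_1/h_2$ is real. Its argument is strictly increasing along circles, so such a zero is real. Hence $z'\ne0$ in the open half-annulus. On the flat part of its boundary,
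\begin{equation}\label{eq:xiH}
(\xi H)'\ge\tfrac12(\gamma+q\xi^{-2})\ge\tfrac14|H| .
\end{equation}

Let $f=\sqrt{z'}$. On the flat boundary \eqref{eq:EL} reads $Gf=\sigma\bar f-Uf$. By (RH), $f$ is smooth there, and the definition of $H$ gives
\begin{equation}\label{eq:wr}
2\sigma\im(\bar ff')+b|f|^4=H .
\end{equation}
At a zero of $f$ the left side would vanish to second order, contrary to \eqref{eq:xiH}. So $F=\log z'=u+i\theta$ is smooth up to the flat boundary, where $\sigma\theta'=H/v-bv$.

We also need uniform estimates. Step 1 and Poisson's formula give $|z'|\le C/|\zeta|$ for $|\zeta|\le\frac12$. Normalize $U(0)=0$. Then $|G|\le C(1+|\zeta|)$, by \eqref{eq:EL} and the maximum principle for $G/(\zeta-i)$. By (RH), the functions $\sqrt r\,f(r\zeta)$ are therefore bounded in $C^{1,1/2}$ near the unit half-circle, uniformly in $n$ and in $2C_1\lambda\le r\le\frac14$.

\emph{Step 3: the two sides of the neck.}
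We have $f\to f_{\out}$ in $C^1_{\rm loc}$ for $0<|\zeta|\le\frac14$. The limit satisfies \eqref{eq:wr} with $H=\gamma$ and a bounded coefficient $b\ge0$. So it has no zeros on the boundary, and none inside by Hurwitz's theorem. Since $v_{\out}$ is integrable, the uniform estimates give $|\xi|v_{\out}\to0$ as $\xi\to0$.

Let $\eps>0$, and choose $r_0<\frac14$ such that $|\xi|v_{\out}<\eps$ for $0<|\xi|\le r_0$. Let $r_n\ge2C_1\lambda$ be minimal such that
\begin{equation}\label{eq:neck}
|\xi|v\le\eps\qquad\text{for }r_n\le|\xi|\le r_0 .
\end{equation}
Then $r_n\to0$, and $\sqrt{r_n}f(r_n\zeta)\to f_{\inn}$ in $C^1_{\rm loc}$ for $|\zeta|\ge1$. This limit satisfies \eqref{eq:wr} with $H=0$, and $v_{\inn}$ is integrable.

We claim that $f_{\inn}\not\equiv0$. If $r_n>2C_1\lambda$, this follows from minimality. If $r_n=2C_1\lambda$, take a cut-off function $\chi\geq0$ equal to $1$ on $[-13,13]$. By \eqref{eq:mass} and \eqref{eq:EL},
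\[
\eta\le\re\int_\R\chi(\xi/\lambda)(U+G)z'\,d\xi .
\]
After rescaling by $\lambda$, the functions $U$ converge locally uniformly, while $z'$ and $Gz'$ are holomorphic and locally bounded up to the boundary. If $f_{\inn}\equiv0$, they tend to zero in $\HH$, so their boundary values tend weakly to zero. This contradicts the inequality and proves the claim.

\emph{Step 4: a Pohozaev identity.}
Define
\[
\cP(r)=\frac\sigma2\int_{-\pi}^0\re\big[(\zeta F')^2\big]_{\zeta=re^{it}}\,dt+r\sum_{\xi=\pm r}\Big(bv+\frac Hv\Big).
\]
We apply Cauchy's theorem to $\zeta F'^2$ on a half-annulus and take imaginary parts. On the flat boundary, $\sigma u'\theta'=-H(1/v)'-bv'$. Integrating by parts, we get for $r_n\le r<r'\le r_0$
\begin{equation}\label{eq:poh}
\begin{split}
\cP(r')-\cP(r)&=\int_{r<|\xi|<r'}\Big(\frac{(\xi H)'}v+bv+\xi b_yy'v\Big)\\
&\ge\frac14\int_{r<|\xi|<r'}\frac{|H|}v-\eps B .
\end{split}
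\end{equation}
Here we used \eqref{eq:xiH}, \eqref{eq:neck}, $b\ge0$ and $|b_y|\le1$.

Choose $R_0>1$ with $f_{\inn}(\pm R_0)\ne0$. Then $\cP(R_0r_n)$ and $\cP(r_0)$ are bounded. By \eqref{eq:poh}, the integrals of $|H|/v$ and $|\theta'|$ over $R_0r_n<|\xi|<r_0$ are bounded. By the maximum principle, $\theta$ has bounded oscillation in the corresponding half-annulus. Consequently $\theta_{\out}$ near $0$ and $\theta_{\inn}$ near $\infty$ are bounded harmonic functions whose boundary values have bounded variation. Moreover $1/v_{\out}$ is integrable.

\emph{Step 5: conclusion.}
Consider either limit, letting $r\to0$ for the outer one and $r\to\infty$ for the inner one. Let $\theta_\pm$ be the limits of $\theta$ along the two half-axes, and put
\[
\beta=\frac{\theta_--\theta_+}\pi,\qquad F_r(\zeta)=F(r\zeta)-F(-ir)+\beta\log(i\zeta),\qquad a(r)=e^{u(-ir)} .
\]
Then $\im F_r\to0$ uniformly for $\frac14<|\zeta|<4$. By Zygmund's theorem on the exponential integrability of conjugate functions, $v(r\xi)/a(r)$ and its reciprocal are bounded in $L^2(\frac12<|\xi|<2)$. In particular the $C^1$ function $f_{\inn}$ has no large real zeros. The integrability of $v$ and of $1/v_{\out}$ now gives
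\begin{equation}\label{eq:a}
r\,a(r)\to0\quad\text{for both limits},\qquad r/a(r)\to0\quad\text{for the outer limit}.
\end{equation}
By the equation for $\theta'$, $\im F_r'\to0$ in $L^2(\frac12<|\xi|<2)$. Hence $F_r'\to0$ in $L^2$ on the half-annulus $1<|\zeta|<\frac32$, and the mean of $\cP$ over $(r,\frac32r)$ tends to $\pi\sigma\beta^2/2$. Passing to the limit in \eqref{eq:poh}, we find
\begin{equation}\label{eq:beta}
\beta_{\out}^2\ge\beta_{\inn}^2-\eps B .
\end{equation}

Let $\bar u(r)$ be the mean of $u$ over the half-circle of radius $r$. Then $\bar u=\log a+o(1)$ and $r\bar u'=(\theta(r)-\theta(-r))/\pi\to-\beta$. So \eqref{eq:a} gives $\beta_{\inn}\ge1$ and $|\beta_{\out}|\le1$. For the outer limit we have more precisely
\[
r\bar u'(r)=-\beta_{\out}+\frac1{\pi\sigma}\int_{-r}^r\Big(\frac\gamma v-bv\Big).
\]
If $\beta_{\out}=1$, then $a\to\infty$ and $\int_{-r}^r1/v=O(r)$. As $b\ge0$, this gives $(\bar u+\log r)'\le C$, contrary to $ra\to0$. If $\beta_{\out}=-1$, then $a\to0$ and $\int_{-r}^rv=O(r)$. This gives $(\bar u-\log r)'\ge-C$, contrary to $r/a\to0$. Hence $|\beta_{\out}|<1$. Since $\beta_{\out}$ does not depend on $\eps$, \eqref{eq:beta} fails for small $\eps$.
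\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:per}]
By \eqref{eq:entropy}, Proposition \ref{prop:comp} applies to the limits constructed in Section \ref{sec:reg}. Thus $v\le C<M$ for large $n$, and $H\equiv\gamma$. As in Step 2, $z$ is smooth, $z'\ne0$ on $\overline\HH$, and $\sigma\theta'=\gamma/v-bv$. The proof of \eqref{eq:top} gives $b>1/n$ for large $n$, and so $b=\gamma-y$ and $V=y^2/2$ along the surface. The map $\sigma^{-1/2}z(\sigma^{1/2}\zeta)$ is then a wave with parameter $\gamma/\sqrt\sigma$. It has the same index, its action is $\sigma^{-3/2}E_\sigma$, and $S$ is divided by $\sqrt\sigma$.
\end{proof}

\section{The length bound}

In this section $z$ is a wave with $0<\gamma<1$, period $\ell\ge10^4$ and index at most one. All constants $C$ are absolute. We view one period of the surface as a circle with arclength $s$. For complex functions $\phi$ on this circle, put
\begin{equation}\label{eq:L}
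L(\phi)=\int\big(|\phi_s+ib\phi|^2+(\cos\theta-b^2)|\phi|^2\big)\,ds .
\end{equation}

\begin{lemma}\label{lem:levi}
There are points $s_1,s_2$ such that $L(\phi)\ge0$ for every Lipschitz function $\phi$ which vanishes near $s_1$ and $s_2$.
\end{lemma}

\begin{proof}
Whenever $z'\neq0$ on $\overline\HH$, we have $\int\varphi/z'=\int\varphi$, and so
\[
J'[\varphi]=\int(\gamma v^{-2}-b-\kappa)\im(\bar z'\varphi).
\]
Given a real function $N$, take $\varphi=z'p$, where $p$ is holomorphic with $\im p=\rho:=N/v$. The normal velocity is $N$. Apart from tangential terms, which cancel by \eqref{eq:bern}, the variations of $y$, $\kappa$ and $\log v$ are $N\cos\theta$, $N_{ss}+\kappa^2N$ and $\Lambda\rho-\kappa N$. Since $\gamma v^{-2}=\kappa+b$, the second variation is
\[
\int\big(|N_s|^2+(\cos\theta+\kappa^2+2\kappa b)|N|^2\big)\,ds-2\gamma\int\bar\rho\,\Lambda\rho .
\]
As a Hermitian form in complex $N$, this still has index at most one. By Plancherel's theorem,
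\[
-\gamma\int\bar\rho\,\Lambda\rho\le\gamma\int\im(\bar\rho\rho')=\int(\kappa+b)\im(\bar NN_s)\,ds .
\]
So the form is bounded above by $L(e^{i\theta}N)$, and $L$ has index at most one.

Call an open arc stable if $L\ge0$ for functions compactly supported in it. As $L$ is local, of two disjoint arcs at least one is stable. Fix $s_1$ and let $(s_1,s_2)$ be the longest stable arc starting at $s_1$. Every longer arc is unstable, so the complementary arc is stable too.
\end{proof}

Let $\Gamma$ be the set of points within arclength $1000$ of $\{s_1,s_2\}$. Let $X=\xi-x$ be the conjugate function of $y$.

\begin{lemma}\label{lem:depth}
We have $0<b\le1.49$ outside $\Gamma$, and
\[
\|y\|_\infty\le C,\qquad\int_\Gamma(1+v)\,d\xi\le C,\qquad\|X\|_\infty\le C\log(2+\|y\|_2).
\]
\end{lemma}

\begin{proof}
On a stable arc we take $\phi=\chi\exp(-i\int b\,ds)$ with $\chi$ real and compactly supported. This gives
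\begin{equation}\label{eq:hardy}
\int\big(\chi_s^2+(\cos\theta-b^2)\chi^2\big)\,ds\ge0 .
\end{equation}
By Sturm's theorem, $\chi_{ss}=(\cos\theta-b^2)\chi$ has a positive solution on the arc. The function $\omega=-\chi_s/\chi$ satisfies $\omega_s=\omega^2+b^2-\cos\theta$. Put
\[
h(b)=\big(1-b^2/3-b^4/18\big)_+ .
\]
In Appendix \textbf{B} we check that $h^2+b^2\ge\sqrt{1+h_b^2}$ and that $h=0$ for $b\ge1.485$. Since $b_s=-\sin\theta$, it follows that
\[
(\omega\pm h)_s\ge\omega^2-h^2 .
\]
Thus $(\omega-h)_s\ge(\omega-h)^2$ where $\omega>h$, and $(\omega+h)_s\ge(\omega+h)^2$ where $\omega<-h$. As $\omega$ does not blow up inside the arc, $|\omega|\le h+1/d$, where $d$ is the distance to its ends.

Suppose that $b>1.49$ at a point outside $\Gamma$. On the arc of length $1/100$ centred there we have $h=0$, $\omega_s\ge1$ and $|\omega|\le1/999$. This is impossible. The first claim follows with \eqref{eq:top}. Since $|y_s|\le1$ and the circle has length at least $\ell$, we also get $|y|\le C$.

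Consequently $X$ is bounded in $\mathrm{BMO}(\R)$. On each component of $\Gamma$, the function $\xi-X=x$ has bounded oscillation. So these components have bounded length in $\xi$, which gives the bound on $\int_\Gamma(1+v)$.

Testing \eqref{eq:hardy} with a trapezoid shows that $\int\cos\theta\,ds\ge-4$ over every stable arc. Hence $X(\xi_2)\le X(\xi_1)+13$ for $\xi_1\le\xi_2\le\xi_1+1$. It therefore suffices to bound the means of $X$ over unit intervals. By the BMO bound, they differ by at most $C\log(1+R)$ from its means over intervals of length $R=\min(\ell,1+\|y\|_2^2)$. The latter have modulus at most one, because $\|X\|_2\le\|y\|_2$ and $\int X=0$.
\end{proof}

Let $f=f_1+if_2=\sqrt{z'}$, with $f\to1$ as $\im\zeta\to-\infty$. Then $v-x'=2f_2^2$, and $(f-1)^2$ has mean zero. Hence
\begin{equation}\label{eq:f}
\int(f_1-1)^2=\int f_2^2=S/2,\qquad x'-1=2(f_1-1)+(f_1-1)^2-f_2^2 .
\end{equation}
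If $J\le10$, then \eqref{eq:J}, \eqref{eq:f} and $|y|\le C$ give $\frac12\|y\|_2^2\le10+C\|y\|_2\sqrt S+CS$, and so
\begin{equation}\label{eq:y2}
\|y\|_2^2\le C(1+S).
\end{equation}
We need two more identities. The variations $y\mapsto ty$ and $y\mapsto y+t$ give
\begin{equation}\label{eq:ray}
\int(v-\cos\theta)=\int\big((2\gamma y-\tfrac32y^2)(x'-1)-y^2\big)
\end{equation}
and $\int yx'=0$. Since $z'$ has no zeros, $\int\theta'=0$, and \eqref{eq:bern} yields
\begin{equation}\label{eq:turn}
\int\Big(\frac1v-v\Big)=-\frac1\gamma\int y\,(v-x').
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $\psi$ be a function of $y$ with $\psi(0)=0$ and $0\le\psi_y\le1$. We test $L$ with
\[
\phi=p(y)+iX,\qquad p(y)=y+\psi(y).
\]
Choose $\chi_1^2+\chi_2^2=1$ with bounded $s$-derivatives, such that $\chi_1=0$ near $s_1,s_2$ and $\chi_2=0$ outside $\Gamma$. Then
\[
L(\phi)=L(\chi_1\phi)+L(\chi_2\phi)-\int(\chi_{1,s}^2+\chi_{2,s}^2)|\phi|^2\,ds .
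\]
By Lemmas \ref{lem:levi} and \ref{lem:depth} and by \eqref{eq:y2},
\begin{equation}\label{eq:low}
L(\phi)\ge-C\|\phi\|_\infty^2\ge-C\log^2(2+S).
\end{equation}

On the other hand, $X'=1-x'$. Expanding \eqref{eq:L} and integrating by parts, we find
\[
L(\phi)=\int\Big(\frac{p_y^2y'^2+(x'-1)^2}v-\Big(4bp+2\int_0^yp\Big)(x'-1)+(p^2+X^2)x'\Big).
\]
Here $\int X^2x'=\int X^2\le\int y^2$, and
\[
\frac{y'^2}v\le2(v-x'),\qquad\frac{y'^2+(x'-1)^2}v=2(v-\cos\theta)+\frac1v-v .
\]
Inserting \eqref{eq:ray} and \eqref{eq:turn}, we obtain
\[
L(\phi)\le\int\Big(\big(2\psi_y(2+\psi_y)-y/\gamma\big)(v-x')+\psi(2y+\psi)+W(x'-1)\Big),
\]
where
\begin{equation}\label{eq:W}
W=y^2+(2y-4b)\psi+\psi^2-2\int_0^y\psi .
\end{equation}
For constants $k\ge0$ and $\alpha$, define the following functions of $y$:
\begin{equation}\label{eq:ABC}
\begin{gathered}
\cA=\tfrac12y^2-k\psi(2y+\psi),\qquad\cB=\gamma y-\tfrac12y^2+kW,\\
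\cC=2-\alpha+2ky/\gamma-4k\psi_y(2+\psi_y)+\cB .
\end{gathered}
\end{equation}
We use \eqref{eq:f} and add $\alpha\int((f_1-1)^2-f_2^2)=0$. This gives
\[
J-kL(\phi)\ge\int\Big(\cC f_2^2+(\alpha-\cB)(f_1-1)^2-2\cB(f_1-1)+\cA\Big).
\]
In Appendix \textbf{C} we choose $\psi$, $0\le k\le\gamma/5$ and $0<\alpha<2$ such that, for $0<b\le1.49$ and $y\ne0$,
\begin{equation}\label{eq:cert}
\cC\ge\tfrac1{250},\qquad\cA>0,\qquad\cB+\cB^2/\cA\le\alpha .
\end{equation}
The integrand is then at least $f_2^2/250$ outside $\Gamma$, and at least $-C(1+v)$ on $\Gamma$. With Lemma \ref{lem:depth} and \eqref{eq:low} we conclude that
\[
10\ge J\ge S/500-C\log^2(2+S).
\]
Hence $S\le C$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $0<\gamma\le0.81$. By Theorem \ref{thm:per} there are waves $z_j$ with parameters $\gamma_j\uparrow\gamma$, periods tending to infinity, index at most one and $0<J\le10$. By Theorem \ref{thm:bound}, Lemma \ref{lem:depth} and \eqref{eq:y2}, the quantities $S$, $\|y\|_\infty$ and $\|y\|_2$ are bounded. By \eqref{eq:f}, $\int_Iv\le2+2S$ on unit intervals. So Proposition \ref{prop:comp} gives $v\le C$.

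As in Step 2 of its proof, (RH) on unit half-discs now bounds every derivative of $f$, uniformly on $\overline\HH$ and in $j$. The equation
\[
2\im(\bar ff')+b|f|^4=\gamma_j
\]
shows that $|f|\ge1/C$ on $\R$. The same bound holds in $\HH$, by the maximum principle for $1/f$.

We claim that $\|y\|_\infty+\|f-1\|_\infty$ stays away from zero. Suppose that it tends to zero along a subsequence. The left side of \eqref{eq:ray} equals $S+\int(v-x')/v=(2+o(1))S$. By \eqref{eq:f}, the right side is at most
\[
2\gamma\sqrt{2S}\,\|y\|_2-\|y\|_2^2+o(S+\|y\|_2^2).
\]
Hence $(1-\gamma-o(1))(2S+\|y\|_2^2)\le0$. Then $y\equiv0$, contrary to $J>0$.

After translations we may thus assume that $x_j(0)=0$ and $|y_j(0)|+|f_j(0)-1|\ge1/C$. A subsequence converges smoothly on compact subsets of $\overline\HH$. The limit $z$ solves \eqref{eq:bern} with parameter $\gamma$, and $1/C\le|z'|\le C$. By Fatou's lemma, $y$ and $f-1$ belong to $L^2(\R)$. They are uniformly continuous, so they tend to zero at infinity. By Poisson's formula, $z'\to1$ as $|\zeta|\to\infty$ in $\overline\HH$. If $y\equiv0$, then $z'$ is bounded and real on $\R$, so $f\equiv1$, contrary to the normalization. Thus $z$ is a solitary wave. \qed

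\begin{remark}\label{rem:rest}
The restriction $\gamma\le0.81$ enters only through \eqref{eq:cert}. For any $\gamma<1$, Fatou's lemma gives $\liminf_{j}R_j(\sigma)<\infty$ for almost every $\sigma$, and this bound can replace Theorem \ref{thm:bound} in the proof above. So the speeds below $c_*$ at which no solitary wave exists form a null subset of $(\frac9{10}c_*,c_*)$. By \cite{IK} they do not accumulate at $c_*$. We have not proved that this set is empty.
\end{remark}

\section{Appendix}

\paragraph{\textbf{A}}
We prove the following finite-dimensional case of a result of Fang and Ghoussoub \cite{FG}.

\begin{lemma}
Let $E$ be smooth on a Euclidean space, and let $m$ be its mountain pass level between two points at which $E<m$. Let $p_j$ be paths between them with $\max E(p_j)\to m$, and let $\eps_j\downarrow0$. Suppose that a compact set $K$ contains all points of $p_j$ at which $E\ge m-\eps_j$. Then $K$ contains a critical point of level $m$ and index at most one.
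\end{lemma}

\begin{proof}
Suppose not. We cover $K\cap\{E=m\}$ by open balls $B_1,\dots,B_q$ such that $3B_i$ misses the endpoints and, for some $a>0$, one of the following holds on $3B_i$. Either $\partial_eE\le-a$ for a fixed unit vector $e$, or $\partial_e^2E\le-a$ for all unit vectors $e$ in a fixed plane. Let $0\le\chi_i\le1$ be continuous, equal to $1$ on $2B_i$ and supported in $\frac52B_i$. Fix $r<1$ such that $2qr$ is less than all the radii.

Starting from $p=p_j$, we replace $p(t)$ by $p(t)+r\chi_i(p(t))e(t)$ for $i=1,\dots,q$ in turn. In the first case we take $e(t)=e$. In the second we take a continuous unit vector $e(t)$ in the plane with $E'(p(t))e(t)\le\eps_j/(2q)$. It exists because the projection of $\nabla E(p(t))$ to the plane can be approximated uniformly by curves which avoid the origin.

By Taylor's formula, each step raises $E$ by at most $\eps_j/(2q)$. For a point which started in $B_i$, the $i$th step changes $E$ by at most $\eps_j/(2q)-ar^2/2$. For large $j$, every point of $p_j$ with $E\ge m-\eps_j$ lies in some $B_i$. So the final path lies below the level $m$, a contradiction.
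\end{proof}

\paragraph{\textbf{B}}
We check the properties of $h$ used in Lemma \ref{lem:depth}. Put $t=b^2$. We have $h=0$ exactly when $t\ge\sqrt{27}-3$, and this number lies between $1$ and $1.485^2$. Where $h>0$,
\[
h^2+t\ge1+\frac t3+\frac{t^3}{27},\qquad h_b^2=4t\Big(\frac13+\frac t9\Big)^2 .
\]
Therefore
\[
(h^2+t)^2-1-h_b^2\ge\frac t{81}\,(18-15t+2t^2+2t^3)\ge0,
\]
since $2t^3+9+9\ge3\sqrt[3]{162}\,t\ge15t$.

\medskip
\paragraph{\textbf{C}}
We prove \eqref{eq:cert}. If $\gamma\le\frac12$, take $k=0$, $\psi=0$ and $\alpha=\gamma(\gamma+1.49)$. Then $\cB=\frac12(\gamma^2-b^2)$, and
\[
\cB+\cB^2/\cA=\gamma(\gamma+b)\le\alpha,\qquad\cC\ge2-\tfrac12(\gamma+1.49)^2>0.019 .
\]
Now let $\frac12<\gamma\le0.81$. We take $k=\frac1{10}$, $\alpha=\frac32\gamma$ and
\[
\psi_y=0.3\quad\text{for }y\geq0,\qquad\psi_y=(\tfrac32-b)_+\quad\text{for }y<0 .
\]

\emph{The case $y\ge0$.}
Here $\cA=0.431y^2$ and $\cB=y(0.88\gamma-0.241y)\ge0$. Thus $\cC\ge2-1.215-0.276>\frac12$, and for $y>0$
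\[
\cB+\frac{\cB^2}\cA=\frac{(0.88\gamma-0.241y)(0.88\gamma+0.19y)}{0.431}\le1.8\gamma^2<\alpha .
\]

\emph{The case $y<0$.}
We treat the whole range $b\le\frac32$. Put $d=-y$, $t=\frac32-\gamma-d\ge0$ and $p=t+d/2$. Then $0.345\le p\le1$ and
\[
\psi=-dp,\qquad\psi_y=t,\qquad W=d^2+4bdp+d^2(p^2+t+d/3).
\]
For fixed $\gamma$ we have $\partial_d^2W\le2+10t+2t^2\le14$, so $\partial_d^2\,\cC=-1.8+0.1\,\partial_d^2W<0$. It therefore suffices to bound $\cC$ at the two endpoints. At $d=0$ we have $0.69\le t\le1$ and
\[
\cC=-0.25+0.7t-0.4t^2>0.04 .
\]
At $t=0$ we have $0.69\le d\le1$ and $\gamma d\ge\frac12$. Hence $\frac d{5\gamma}\le0.4d^2$, and
\[
\cC=-\frac14+0.9d^2+\frac{d^3}{30}+\frac{d^4}{40}-\frac d{5\gamma}\ge-\frac14+\frac{d^2}2+\frac{d^3}{30}+\frac{d^4}{40}>0.0046 .
\]

Next write $\cA=ad^2$ and $\cB=-\beta d$. With $e=\gamma(1-0.4p)\ge0.3$, we have
\[
a=0.5-0.2p-0.1p^2\ge0.2,\qquad\beta=e+d\big(0.4-0.4p-0.1p^2-0.1(t+d/3)\big).
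\]
The last condition in \eqref{eq:cert} reads $\beta(\beta-ad)\le\alpha a$. Since $\frac23p\le t+d/3\le p$ and $0.345\le p\le1$,
\[
0<\beta\le e+0.23d,\qquad\beta-ad\le e-0.19d .
\]
We may assume $\beta-ad>0$. Then
\[
\beta(\beta-ad)\le e^2+0.04ed-0.0437d^2\le1.01e^2\le0.82\,\gamma(1-0.4p)^2 .
\]
Finally,
\[
0.82(1-0.4p)^2-1.5a=0.07-0.356p+0.2812p^2 .
\]
This convex function is negative at $p=0.345$ and at $p=1$, and hence in between. This proves \eqref{eq:cert}.

\begin{thebibliography}{99}

\bibitem{Ba} K.~I. Babenko, \emph{Some remarks on the theory of surface waves of finite amplitude}, Soviet Math. Dokl. \textbf{35} (1987), 599--603.

\bibitem{BR} J. Bellazzini and D. Ruiz, \emph{Finite energy traveling waves for the Gross--Pitaevskii equation in the subsonic regime}, Amer. J. Math. \textbf{145} (2023); arXiv:1911.02820.

\bibitem{BGS} F. Borer, L. Galimberti and M. Struwe, \emph{``Large'' conformal metrics of prescribed Gauss curvature on surfaces of higher genus}, Comment. Math. Helv. \textbf{90} (2015), 407--428.

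\bibitem{Bu} B. Buffoni, \emph{Existence by minimisation of solitary water waves on an ocean of infinite depth}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 503--516.

\bibitem{CV} P. Constantin and V. Vicol, \emph{Nonlinear maximum principles for dissipative linear nonlocal operators and applications}, Geom. Funct. Anal. \textbf{22} (2012), 1289--1321.

\bibitem{FG} G. Fang and N. Ghoussoub, \emph{Second order information on Palais--Smale sequences in the mountain pass theorem}, Manuscripta Math. \textbf{75} (1992), 81--95.

\bibitem{Ga} L. Galimberti, \emph{``Large'' conformal metrics of prescribed $Q$-curvature in the negative case}, arXiv preprint, 2016.

\bibitem{Gar} J.~B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GW} M.~D. Groves and E. Wahl\'en, \emph{On the existence and conditional energetic stability of solitary gravity-capillary surface waves on deep water}, J. Math. Fluid Mech. \textbf{13} (2011), 593--627.

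\bibitem{Survey} S.~V. Haziot, V.~M. Hur, W.~A. Strauss, J.~F. Toland, E. Wahl\'en, S. Walsh and M.~H. Wheeler, \emph{Traveling water waves --- the ebb and flow of two centuries}, Quart. Appl. Math. \textbf{80} (2022), 317--401.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{No solitary waves in 2D gravity and capillary waves in deep water}, Nonlinearity \textbf{33} (2020); arXiv:1808.07916.

\bibitem{IK} G. Iooss and P. Kirrmann, \emph{Capillary gravity waves on the free surface of an inviscid fluid of infinite depth. Existence of solitary waves}, Arch. Rational Mech. Anal. \textbf{136} (1996), 1--19.

\bibitem{LH} M.~S. Longuet-Higgins, \emph{Capillary-gravity waves of solitary type on deep water}, J. Fluid Mech. \textbf{200} (1989), 451--470.

\bibitem{MM} M.~J. Micallef and J.~D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. \textbf{127} (1988), 199--227.

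\bibitem{Ne} D.~J. Newman, \emph{Pseudo-uniform convexity in $H^1$}, Proc. Amer. Math. Soc. \textbf{14} (1963), 676--679.

\bibitem{Sh} E. Shargorodsky, \emph{An estimate for the Morse index of a Stokes wave}, Arch. Ration. Mech. Anal. \textbf{209} (2013); arXiv:1203.5811.

\bibitem{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. \textbf{160} (1988), 19--64.

\bibitem{VD} J.-M. Vanden-Broeck and F. Dias, \emph{Gravity-capillary solitary waves in water of infinite depth and related free-surface flows}, J. Fluid Mech. \textbf{240} (1992), 549--557.

\end{thebibliography}

\end{document}
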